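\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{regconj}[equation]{Regularity Conjecture}
\newtheorem{question}[equation]{Question}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\aut}{\operatorname{Aut}}

\begin{document}

\title[Partial regularity of quasiconformal mappings]{Partial regularity of quasiconformal mappings in rigid Carnot groups and manifolds of finite type}
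\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quasiconformal homeomorphism between equiregular subriemannian manifolds with rigid tangent cones is smooth on an open dense set. Thus the Regularity Conjecture of Kleiner--M\"uller--Xie holds off a closed nowhere dense set in every rigid Carnot group, and the conjecture itself is equivalent to unique continuation. It also follows that a manifold is locally quasiconformal to a rigid Carnot group only if its distribution is flat, and that for locally homogeneous distributions of finite type the quasiconformal and smooth local classifications agree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Background and overview}
A diffeomorphism between equiregular subriemannian manifolds is locally quasiconformal exactly when it is contact, that is, when it respects the horizontal distributions. A Carnot group is called \emph{rigid} if its local contact diffeomorphisms form a finite dimensional family \cite{OW}, and we say that an equiregular manifold has \emph{finite type} if all its tangent cones are rigid. Only groups containing very degenerate elements fail to be rigid (Theorem~\ref{thm_rigid}). In finite type, the work of Cartan and Tanaka \cite{Car,Tan} describes the smooth contact mappings, and provides curvature invariants which obstruct their existence.

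In rigidity theory one meets mappings which are merely quasiconformal, and much less is known about these. They have one horizontal derivative almost everywhere \cite{Pan1,MM}, whereas the Cartan--Tanaka theory uses several derivatives in all directions. Two problems express the hope that this makes no difference. The first was posed by Kleiner, M\"uller and Xie, and the second by Pansu.

\begin{regconj}[\cite{KMX1}]\label{conj}
Quasiconformal homeomorphisms between open subsets of a rigid Carnot group are smooth.
\end{regconj}

\begin{question}[{\cite[Section 1.4]{Pan2}}]\label{question}
If two equiregular manifolds are quasiconformally homeomorphic, are their distributions smoothly equivalent?
\end{question}

The conjecture has been verified for particular groups: those whose graded automorphisms are conformal \cite{Pan1,CC}, the rigid Iwasawa groups of special linear groups \cite{KMX3}, and products of groups for which it holds \cite{KMX1}. For an arbitrary rigid group, smoothness was known for mappings which are $C^2$ \cite{OW}, or $C^1$ in the Euclidean sense \cite{Lel} (see also \cite{Aus}). Nonrigid groups are treated in \cite{KMX2}.

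As for Question~\ref{question}, the tangent cone is a quasiconformal invariant \cite{MM}. Le Donne, Ottazzi and Warhurst \cite{LOW} showed that it is not a complete invariant, using tangent cones with so few automorphisms that quasiconformal mappings have to be conformal. In the other direction, Le Donne and Young \cite{LY} showed that a manifold with constant tangent cone $G$ is covered, up to a null set, by countably many bilipschitz images of subsets of $G$. So curvature cannot be detected on sets of positive measure.

In this paper we solve both problems on an open dense set, for all rigid groups and all manifolds of finite type. We do not prove Conjecture~\ref{conj} in full: in general the argument does not show that the exceptional set is empty, or even null.

\subsection*{Statement of results}
All manifolds and distributions are $C^\infty$. Definitions are recalled in Section~\ref{sec_prelim}. The main result is:

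\begin{theorem}\label{thm_main}
Let $f:M\to M'$ be a quasiconformal homeomorphism between equiregular subriemannian manifolds, where $M$ has finite type. Then $f$ restricts to a $C^\infty$ contact diffeomorphism between open dense subsets of $M$ and $M'$.

In particular, a quasiconformal homeomorphism between open subsets of a rigid Carnot group is real analytic on an open dense set.
\end{theorem}

There is no restriction on the step or on the automorphism groups, and the isomorphism type of the tangent cone may vary from point to point. The theorem turns the invariants of the smooth theory into quasiconformal invariants.

\begin{corollary}\label{cor_equivalence}
Let $M$, $M'$ be equiregular manifolds, where $M$ has finite type.
\begin{enumerate}
\item Let $I$, $I'$ be continuous functions on $M$, $M'$ such that $I'\circ\phi=I$ for every local contact diffeomorphism $\phi$; for instance, they may be given by a scalar curvature invariant. Then $I'\circ f=I$ for every quasiconformal homeomorphism $f:M\to M'$.
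\item If both distributions are locally homogeneous, then $M$ and $M'$ are locally quasiconformally equivalent if and only if they are locally contact diffeomorphic.
\item $M'$ is locally quasiconformally equivalent to a rigid Carnot group $G$ if and only if it is locally contact diffeomorphic to $G$.
\end{enumerate}
\end{corollary}

For example, a $(2,3,5)$ distribution is locally quasiconformal, or locally bilipschitz, to its tangent cone precisely when its Cartan quartic vanishes \cite{Car}. For two spheres of different radii rolling on each other, this happens precisely when the ratio of the radii is $3:1$ \cite{BM}.

Our next result does not assume injectivity, or any bound on the distortion.

\begin{theorem}\label{thm_lipschitz}
Let $M$, $M'$ be equiregular manifolds of the same Hausdorff dimension, where $M$ has finite type. If $f:M\to M'$ is locally Lipschitz and $f(M)$ has positive measure, then $f$ is a smooth contact diffeomorphism on some nonempty open set.
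\end{theorem}

Thus if $M'$ has a rigid group $G$ as its tangent cone at every point but has no flat open subset, then every Lipschitz mapping from an open subset of $G$ into $M'$ has null image. This contrasts with the theorem of Le Donne--Young.

We now return to Carnot groups, where the remaining part of Conjecture~\ref{conj} takes a simple form.

\begin{corollary}\label{cor_ucp}
Conjecture~\ref{conj} holds for a rigid group $G$ if and only if the following is true: a quasiconformal embedding of a connected open subset of $G$ into $G$ which fixes a nonempty open set pointwise is the identity.
\end{corollary}

In several situations we obtain regularity everywhere. Here $H_f$ is the metric distortion of $f$, $V_1$ is the first layer of $G$, and $\aut(G)$ is the group of graded automorphisms.

\begin{theorem}\label{thm_everywhere}
For every rigid Carnot group $G$ there is a constant $K_0>1$ such that a quasiconformal homeomorphism $f$ between open subsets of $G$ is real analytic in each of the following cases:
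\begin{enumerate}
\item The Pansu differential of $f$ has a continuous representative.
\item $H_f\leq K_0$.
\item $V_1$ is spanned by $\aut(G)$-invariant subspaces $W$ such that no nonzero $X\in W$ satisfies $[X,V_1]\subset[W,W]$.
\end{enumerate}
\end{theorem}

Case (3) proves the conjecture whenever $\aut(G)$ acts diagonally on $V_1$. By \cite{Yam}, this includes the Iwasawa groups of the split simple Lie groups of types $B_n$, $C_n$ ($n\geq3$), $G_2$, $F_4$, $E_7$ and $E_8$.

\subsection*{Discussion of proofs}
For simplicity consider a Lipschitz mapping $f$ of a rigid group, with horizontal derivative $A$. We look near a Lebesgue point at which $|A|$ is almost equal to its essential supremum. After normalization $A=I+a$, where $a$ is small in $L^2$ on some ball, and extremality says that $|a|^2$ is bounded by a \emph{linear} function of $a$, up to a small error. After integration by parts, the mean of $|a|^2$ on any smaller ball is therefore bounded by the deviation of $f$ from a translation, measured in a weak norm at the scale of that ball.

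Suppose that as the scale decreases, the mean of $|a|^2$ first reaches a small threshold $\eps$ on a ball of radius $r$. Wherever $a$ is small the contact equation can be linearized, and rigidity makes the distance from $f$ to polynomial mappings decay from one scale to the next. The linearization may fail on some balls. However, these fill a proportion $O(\eps)$ of the volume, and their radii are much smaller than $r$. We show that their total effect on all scales above $r$ is $O(\eps^{1+\gamma})$ for some $\gamma>0$. Extremality then gives $\eps\leq C\eps^{1+\gamma}$, which is absurd. So the threshold is never reached, and $f$ is smooth.

For quasiconformal mappings the same argument is applied to the distortion in place of $|A|$. The Jacobian is handled by the degree formula, which is the only consequence of the Pansu pullback theory of \cite{KMX1} that we need.

Several ingredients have well-known precedents. Points where a derivative is nearly maximal are exploited by Preiss \cite{Pre} and Burago--Kleiner \cite{BK}. Excess decay by blow-up is standard in partial regularity theory \cite{Ev}, and the absorption of small scales is modelled on \cite{Sim}. The smoothing of weak contact vector fields in Lemma~\ref{lem_linear} comes from \cite{OW,Aus,Lel}.

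\subsection*{Organization of the paper}
Section~\ref{sec_prelim} contains background. In Section~\ref{sec_regularity} we state the key technical result, the Regularity Theorem, and reduce it to two propositions, which are proved in Sections~\ref{sec_excess} and \ref{sec_extremality}. Section~\ref{sec_manifolds} contains the applications to manifolds, and Section~\ref{sec_groups} those to Carnot groups.

\section{Preliminaries}\label{sec_prelim}

\subsection{Carnot groups}
Let $G$ be a Carnot group with Lie algebra $\fg=V_1\oplus\dots\oplus V_s$, dimension $N$, homogeneous dimension $\nu$ and dilations $\delta_r$, and let $n=\dim V_1$. We fix a graded basis $\hat X_1,\dots,\hat X_N$ of left invariant vector fields, with $\hat X_i\in V_{\deg i}$ and $\hat X_1,\dots,\hat X_n$ orthonormal in $V_1$. The dual coframe is denoted by $\hat\omega^1,\dots,\hat\omega^N$.

Exponential coordinates identify $G$ with $\R^N$. The frame and the coframe then have polynomial coefficients and determinant $1$, and $\hat\omega^i=du^i$ for $i\leq n$. We write $B_t\subset G$ for the Carnot--Carath\'eodory ball of radius $t$ about $0$, and $|\cdot|$ for the Euclidean norm of a vector or matrix. The degree of a polynomial is its ordinary degree, unless we call it weighted.

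For a vector field $v$ on an open subset of $G$, put
\begin{equation}\label{eqn_L}
(Lv)^\alpha_i=\hat\omega^\alpha([\hat X_i,v]),\qquad i\leq n<\alpha.
\end{equation}
The solutions of $Lv=0$ are the contact vector fields.

\begin{theorem}[\cite{Tan,OW}]\label{thm_rigid}
$G$ is rigid if and only if $\operatorname{ad}X$ has rank at least $2$ on $\fg\otimes\C$ for every nonzero $X\in V_1\otimes\C$. In that case there is a finite dimensional Lie algebra $\fc$ of polynomial vector fields whose restrictions to any connected open set are exactly the smooth contact vector fields on that set.
\end{theorem}

Rigidity enters the Regularity Theorem only through the following lemma.

\begin{lemma}\label{lem_linear}
Suppose $G$ is rigid. For every $k$ there is a $k'$ with the following property. If $v$ is a distributional vector field on $B_1$ and $Lv$ is a polynomial of degree $\leq k$, then $v$ is a polynomial of degree $\leq k'$.
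\end{lemma}

\begin{proof}
Represent $v$ by its components $\hat\omega^i(v)$. Then $L$ is a matrix of left invariant operators, so it commutes with right invariant vector fields and with convolution on the left. If $Lw=0$ for a distribution $w$, then the mollifications of $w$ are smooth contact fields on smaller balls. They lie in the finite dimensional space $\fc$, and hence so does $w$.

A product of $l$ horizontal right invariant fields lowers the weighted degree of a polynomial by $l$. For $l>sk$, every such product therefore sends $v$ into $\fc$. Consequently all products of some fixed length $l'$ annihilate $v$. By homogeneity, a coordinate derivative of order $\geq l'$ is a combination, with polynomial coefficients, of products of length $\geq l'$. So the components of $v$ are polynomials of degree $<l'$.
\end{proof}

\subsection{Equiregular manifolds}
A subriemannian manifold $M$ is equiregular if the brackets of horizontal vector fields of length $\leq k$ span a subbundle $H^k$ for each $k$, and $H^s=TM$. Its tangent cone at $x$ is the Carnot group with Lie algebra $\fg_x=\bigoplus_kH^k_x/H^{k-1}_x$. A frame $X_1,\dots,X_N$ is \emph{adapted} if $H^k$ is spanned by the $X_i$ with $\deg i\leq k$. It induces a graded basis of every $\fg_x$, whose structure constants depend smoothly on $x$.

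Our statements about manifolds are local and do not depend on the subriemannian metric. So when a frame has been chosen, we take $X_1,\dots,X_n$ to be orthonormal and use the volume form dual to the frame. Locally, $M$ is Ahlfors $\nu$-regular \cite{Gro}, and the $(1,1)$-Poincar\'e inequality holds on balls \cite{Jer}.

For $x\in M$ and $\rho>0$ define a rescaled chart and a rescaled frame by
$$
\Psi_{x,\rho}(u)=\exp\Big(\sum_i\rho^{\deg i}u^iX_i\Big)(x),\qquad
X_i^{x,\rho}=\Psi_{x,\rho}^*(\rho^{\deg i}X_i),
$$
and let $T_{x,\rho}(z,u)=\exp(\sum_iu^iX_i^{x,\rho})(z)$. Then $\Psi_{x,\theta\rho}=\Psi_{x,\rho}\circ\delta_\theta$, and
\begin{equation}\label{eqn_transition}
\Psi_{y,\sigma\rho}(u)=\Psi_{x,\rho}\big(T_{x,\rho}(z,\delta_\sigma u)\big)\qquad\text{when }y=\Psi_{x,\rho}(z).
\end{equation}

\begin{theorem}[{\cite[Section 1.4]{Gro}, \cite{Vod}; see also \cite[Appendix A]{KMX1}}]\label{thm_blow_up}
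Let $G$ be the tangent cone at $p\in M$, with the basis induced by the frame. As $(x,\rho)\to(p,0)$, the maps $\Psi_{x,\rho}$ are embeddings on sets which exhaust $\R^N$, we have $X_i^{x,\rho}\to\hat X_i$ in $C^\infty_{\loc}$, and the distances $\rho^{-1}\Psi_{x,\rho}^*d$ converge locally uniformly to the distance of $G$.
\end{theorem}

It follows that $T_{x,\rho}$ converges in $C^\infty_{\loc}$ to the multiplication of $G$.

\subsection{Sobolev mappings}
Let $M$, $M'$ have adapted frames $\{X_i\}$, $\{Y_i\}$ with the same degrees. Objects attached to $M'$ carry a prime. By a \emph{Sobolev mapping} we mean a continuous mapping $f$ from an open subset of $M$ to $M'$ which lies in $W^{1,q}_{\loc}$ for some $q>\nu$, in the sense of \cite{KMX1}. Locally Lipschitz mappings are examples.

Such a mapping has almost everywhere a Pansu differential, which is a graded homomorphism $D_Pf(x):\fg_x\to\fg'_{f(x)}$ \cite{Vod}. We view it as a block diagonal matrix, and write $A(x)$ for its first block and $J_f(x)$ for its determinant. Then $A\in L^q_{\loc}$, and for smooth functions $h$ on $M'$ we have
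\begin{equation}\label{eqn_chain}
X_i(h\circ f)=\sum_{k\leq n}A_{ki}\,(Y_kh)\circ f,\qquad i\leq n,
\end{equation}
in the sense of distributions. Since the first layer generates, $A(x)$ determines $D_Pf(x)$, and a bound on $A$ gives a locally uniform bound on $D_Pf$.

By the Approximation Theorem of \cite[Appendix A]{KMX1}, $f$ is a locally uniform limit of smooth mappings whose pullbacks of any continuous $N$-form converge in $L^1_{\loc}$ to its Pansu pullback by $f$. Hence the degree formula holds:
\begin{equation}\label{eqn_degree}
\int_\Omega(\psi\circ f)\,J_f\,d\vol=\int_{M'}\psi\,\deg(f,\Omega,\cdot)\,d\vol'.
\end{equation}
Here $\Omega$ is open and relatively compact in the domain of $f$, and $\psi$ is continuous with compact support disjoint from $f(\partial\Omega)$.

\subsection{Quasiconformal mappings}
A homeomorphism $f$ is quasiconformal if
$$
H_f:=\sup_x\,\limsup_{r\to0}\frac{\sup\{d(f(x),f(y)):d(x,y)\leq r\}}{\inf\{d(f(x),f(y)):d(x,y)\geq r\}}<\infty.
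$$
A quasiconformal homeomorphism of equiregular manifolds is locally $\eta$-quasisymmetric, it is a Sobolev mapping, and its Pansu differential is almost everywhere an isomorphism with distortion at most $H_f$ \cite{HK,MM}. In a Carnot group $G$, the function $\eta$ depends only on $G$ and an upper bound for $H_f$; see \cite[Section 2.3]{KMX1}. By \eqref{eqn_degree}, the sign of $J_f$ is locally constant.

\begin{lemma}\label{lem_oscillation}
If $f$ is $\eta$-quasisymmetric near a point, then all small balls $B=B(x,\rho)$ near that point satisfy
$$
\diam f(B)\leq C\rho\fint_B|A|,
$$
where $C$ depends only on $\eta$ and the local geometry.
\end{lemma}

\begin{proof}
Let $h=d(f(x),f(\cdot))$ and $b=\sup_Bh$. Then $h\geq b/\eta(2)$ on $B\setminus B(x,\rho/2)$. If $t>0$ is small enough in terms of $\eta$, then $h\leq\eta(2t)b\leq b/(2\eta(2))$ on $B(x,t\rho)$. Both sets occupy a definite proportion of $B$, so the mean oscillation of $h$ on $B$ is at least $b/C$. Now apply the Poincar\'e inequality.
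\end{proof}

\section{The Regularity Theorem}\label{sec_regularity}

In Sections~\ref{sec_regularity}--\ref{sec_extremality} the manifold $M$ has finite type. We fix points $p\in M$, $p'\in M'$, and adapted frames $\{X_i\}$, $\{Y_i\}$ whose induced bases of $\fg_p$ and $\fg'_{p'}$ have the same degrees and structure constants. Both tangent cones are thereby identified with one rigid group $G$. After shrinking the manifolds we may assume that the frames are globally defined.

Given a Sobolev mapping $f$ and a scale factor $\lambda>0$, put
$$
a=\lambda^{-1}A-I,\qquad J=\lambda^{-\nu}J_f,\qquad \E(x,\rho)=\fint_{B(x,\rho)}|a|^2 .
$$

\begin{definition}
A sequence of Sobolev mappings $f_j:B(x_j,100R_j)\to M'$ with scale factors $\lambda_j$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $x_j\to p$, $f_j(x_j)\to p'$, $R_j\to0$, and $\lambda_j\leq R_j^{-1/2}$.
\item[(A2)] There is a constant $C_0$ such that, for all $j$, $x\in B(x_j,20R_j)$ and $\rho\leq20R_j$,
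$$
\diam f_j(B(x,\rho))\leq C_0\lambda_j\rho\fint_{B(x,\rho)}(1+|a|).
$$
\item[(A3)] $\E(x_j,100R_j)\to0$.
\end{itemize}
\end{definition}

We usually drop the index from $f_j$, $R_j$, $\lambda_j$, as we have already done for $a$ and $\E$. The symbol $o(1)$ refers to $j\to\infty$.

\begin{theorem}[Regularity Theorem]\label{thm_regularity}
Suppose that an admissible sequence satisfies almost everywhere
\begin{equation}\label{eqn_extremal}
|a|^2\leq c_j\,(J-1)+\xi_j(a)+\zeta_j,
\end{equation}
where $\{c_j\}$ is a bounded sequence of real numbers, $\{\xi_j\}$ is a bounded sequence of linear forms, and $\zeta_j\to0$. Then for all large $j$, the mapping $f_j$ is a smooth contact local diffeomorphism on $B(x_j,R_j/2)$.
\end{theorem}

We deduce this from two propositions concerning the condition
\begin{equation}\label{eqn_all_scales}
\E(x,\rho)\leq\eps\quad\text{for all }x\in B(x_j,R)\text{ and }0<\rho\leq10R.
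\end{equation}

\begin{proposition}\label{prop_smooth}
Given an admissible sequence and an integer $k_0\geq1$, there is an $\eps>0$ such that for all large $j$, condition \eqref{eqn_all_scales} implies that $f$ is $C^{k_0}$, in the ordinary sense, on $B(x_j,R/2)$.
\end{proposition}

\begin{proposition}\label{prop_propagation}
If an admissible sequence satisfies \eqref{eqn_extremal}, then for each $\eps>0$, condition \eqref{eqn_all_scales} holds for all large $j$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_regularity} using the two propositions]
For every $k_0$, the propositions show that under the hypotheses of the theorem, $f_j$ is $C^{k_0}$ on $B(x_j,R_j/2)$ once $j$ is large in terms of $k_0$. We first draw a consequence.

\medskip
\emph{Claim. Let $f$ be a Sobolev mapping from an open subset of $M$ to $M'$ for which $A$ is continuous and invertible. Then $f$ is a smooth contact local diffeomorphism.}
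\medskip

Fix a point $x$. Any limit $\Phi$ of $D_Pf(y)$ as $y\to x$ is a graded homomorphism $\fg_x\to\fg'_{f(x)}$ with first block $A(x)$. It is surjective, and hence bijective. Take $p=x$, $p'=f(x)$, and replace $Y_i$ by $\sum_k\Phi_{ki}Y_k$, so that $A(x)=I$. Since $f$ is locally Lipschitz, its restrictions to shrinking balls about $x$ form an admissible sequence with $\lambda_j=1$. They satisfy \eqref{eqn_extremal} with $c_j=0$ and $\xi_j=0$. So $f$ is $C^{k_0}$ near $x$. As $x$ and $k_0$ are arbitrary, $f$ is smooth. It is contact by \eqref{eqn_chain}, and its derivative is block triangular with diagonal part $D_Pf$. This proves the claim.

Now apply the propositions to the given sequence with $k_0=1$ and $\eps\leq\frac14$. For large $j$, the matrix $a$ is continuous on $B(x_j,R/2)$ and $|a|\leq\frac12$ there. The claim completes the proof.
\end{proof}

Both propositions are proved by studying the rescaled mappings
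$$
f_{x,\rho}=(\Psi'_{f(x),\lambda\rho})^{-1}\circ f\circ\Psi_{x,\rho},\qquad a_{x,\rho}=a\circ\Psi_{x,\rho},
$$
for $x\in B(x_j,4R)$ and $\rho\leq R$. In this range $\lambda\rho\leq\rho^{1/2}$, and $f(x)\to p'$ uniformly by (A1)--(A3). So Theorem~\ref{thm_blow_up} applies in both the source and the target, uniformly in $(x,\rho)$.

When $(x,\rho)$ is fixed, we write $F$, $a$, $X_i$, $Y_i$ for $f_{x,\rho}$, $a_{x,\rho}$, $X_i^{x,\rho}$, $Y_i^{f(x),\lambda\rho}$. Then $F(0)=0$, and \eqref{eqn_chain} becomes
\begin{equation}\label{eqn_contact}
X_iF=Y_i(F)+\sum_{k\leq n}a_{ki}Y_k(F),\qquad i\leq n.
\end{equation}

\begin{lemma}\label{lem_close}
Given an admissible sequence and $\zeta>0$, there is an $\eps>0$ such that the following holds for all large $j$. If $x\in B(x_j,4R)$, $\rho\leq R$ and $\E(x,10\rho)\leq\eps$, then $f_{x,\rho}$ is defined on $\bar B_3$ and $|f_{x,\rho}-\id|\leq\zeta$ there.
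\end{lemma}

\begin{proof}
If not, the conclusion fails along a subsequence, for pairs $(x,\rho)$ with $\E(x,10\rho)\to0$. By (A2) the mappings $F$ are defined and uniformly bounded on $B_5$. Also by (A2), for each small $t>0$ their oscillation on balls of radius $t$ centered in $B_4$ is eventually at most $Ct$. So a subsequence converges uniformly on $B_4$ to a continuous mapping $g$ with $g(0)=0$.

Passing to the limit in \eqref{eqn_contact} gives $\hat X_ig=\hat X_i(g)$ for $i\leq n$. Thus $g(u)u^{-1}$ is constant along the integral curves of these fields. By Chow's theorem $g=\id$, which is a contradiction.
\end{proof}

\section{Polynomial approximation of rescaled mappings}\label{sec_excess}

In this section we compare the distance from $f$ to polynomials at three different scales, and deduce Proposition~\ref{prop_smooth}. We fix an admissible sequence and an integer $m>\nu$.

\subsection{The excess}
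Let $\Lambda\geq1$ be a parameter. If $f(\Psi_{x,\rho}(\bar B_1))\subset\Psi'_{f(x),\lambda\rho}(B_2)$, define
\begin{equation}\label{eqn_excess}
e(x,\rho)=\min\Big\{1,\ \min_P\int_{B_1}|f_{x,\rho}-P|\,(1+\Lambda|a_{x,\rho}|)\,du\Big\},
\end{equation}
where $P$ runs over all polynomial mappings $\R^N\to\R^N$ of degree at most $m+s$. Otherwise put $e(x,\rho)=1$. This is a Borel function of $x$. Note that $P$ is not required to be contact. When $e(x,\rho)<1$, the coefficients of a minimizer are bounded by a constant depending only on $G$ and $m$.

We need some terminology for the errors caused by curvature. Consider a sequence of scales $\rho\to0$, and smooth maps whose domains exhaust a Euclidean space. We call these maps \emph{almost polynomial of degree $k$} if, on each compact set, their derivatives of each order are uniformly bounded, and those of each order greater than $k$ are $O(\rho^{m+1})$. By Taylor's formula they then differ from polynomials of degree $\leq k$ by $O(\rho^{m+1})$ on compact sets. Sums, products and compositions of almost polynomial maps are almost polynomial, with a degree depending only on the given degrees.

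The $k$-th component of $X_i^{x,\rho}$ is $\rho^{\deg i-\deg k}$ times that of $X_i^{x,1}\circ\delta_\rho$, and there is a similar formula for the dual coframe. Also
$$
T_{x,\rho}(z,u)=\delta_\rho^{-1}T_{x,1}(\delta_\rho z,\delta_\rho u).
$$
So the derivatives of order $l$ of all these maps are $O(\rho^{l-s})$, and they are bounded by Theorem~\ref{thm_blow_up}. In the target the same holds with $\lambda\rho\leq\rho^{1/2}$ in place of $\rho$. Hence \emph{the rescaled frames, their coframes, and the maps $T$, $T'$ are almost polynomial of degree $2m+s+2$.}

Next we linearize \eqref{eqn_contact} about a polynomial $P$. Let $\{\omega^\alpha\}$ be the coframe dual to the rescaled frame $\{Y_i\}$. For $i\leq n<\alpha$ put
$$
\Delta^\alpha_i=\omega^\alpha(P)\,X_iP,\qquad
(L_Pw)^\alpha_i=\omega^\alpha(P)\big(X_iw-DY_i(P)\,w\big).
$$
Thus $\Delta$ measures the failure of $P$ to be contact. Since $\omega^\alpha(P)Y_k(P)=0$ for $k\leq n$, equation \eqref{eqn_contact} gives
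$$
\omega^\alpha(P)X_iF=\omega^\alpha(P)\Big(Y_i(F)-Y_i(P)+\sum_{k\leq n}a_{ki}\big(Y_k(F)-Y_k(P)\big)\Big).
$$
So as long as $F$ and $P$ stay bounded,
\begin{equation}\label{eqn_linearized}
|L_P(F-P)+\Delta|\leq C\,|F-P|\,\big(|F-P|+|a|\big).
\end{equation}
If the coefficients of $P$ stay bounded, then $\Delta$ is almost polynomial, of a degree depending only on $m$ and $s$. If $P\to\id$, then the coefficients of $L_P$ converge smoothly to those of the operator $L$ in \eqref{eqn_L}.

\subsection{Comparison of three scales}

\begin{lemma}\label{lem_three_scales}
Suppose that $\theta>0$ is small enough, then $\sigma>0$ is small enough, and then $\Lambda$ is large enough. Then the following holds for all large $j$. If $x\in B(x_j,3R)$, $\rho\leq R$ and $\E(x,10\rho)\leq\Lambda^{-4}$, then
\begin{equation}\label{eqn_three_scales}
e(x,\theta\rho)\leq\theta^me(x,\rho)+\sigma^{3/4}\fint_{B(x,\rho)}e(\cdot,\sigma\rho)+\rho^m.
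\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta,\sigma\in(0,\frac18)$, and suppose the assertion fails for arbitrarily large $\Lambda$. After passing to a subsequence, we have $\Lambda\to\infty$ and pairs $(x,\rho)$ as in the statement which violate \eqref{eqn_three_scales}. Writing $E=e(x,\theta\rho)$, we get
\begin{equation}\label{eqn_violation}
e(x,\rho)\leq\theta^{-m}E,\qquad\fint_{B(x,\rho)}e(\cdot,\sigma\rho)\leq\sigma^{-3/4}E,\qquad\rho^m\leq E.
\end{equation}
In this proof the constants $C$, and all bounds on degrees, are independent of $\theta$ and $\sigma$.

By Lemma~\ref{lem_close}, $F=f_{x,\rho}\to\id$ uniformly on $\bar B_3$. Also $\Lambda\int_{B_3}|a|\leq C\Lambda^{-1}\to0$. Hence $e(x,\rho)\to0$, and a minimizer $P$ in \eqref{eqn_excess} tends to the identity. Put $v=(F-P)/E$, so that
\begin{equation}\label{eqn_v_bound}
\int_{B_1}|v|\,(1+\Lambda|a|)\leq\theta^{-m}.
\end{equation}
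We may assume that $v$ converges weakly on $B_1$ to a measure $v_\infty$, of mass at most $\theta^{-m}$.

\medskip
\emph{Step 1: $v_\infty$ is a polynomial of bounded degree.}

By \eqref{eqn_linearized} and \eqref{eqn_v_bound},
$$
\|L_Pv+E^{-1}\Delta\|_{L^1(B_1)}\leq C\theta^{-m}\big(\sup_{B_1}|F-P|+\Lambda^{-1}\big)\to0.
$$
So $E^{-1}\Delta\to-Lv_\infty$ as distributions. Since $\rho^{m+1}/E\leq\rho$, the maps $E^{-1}\Delta$ differ by $o(1)$ from polynomials of bounded degree. Hence $Lv_\infty$ is such a polynomial, and Lemma~\ref{lem_linear} applies.

\medskip
\emph{Step 2: We have}
\begin{equation}\label{eqn_strong}
\int_{B_{1/4}}|v-v_\infty|\,(1+\Lambda|a|)\leq C\sigma^{1/4}+o(1).
\end{equation}

For $z\in B_{1/2}$ put $y=\Psi_{x,\rho}(z)$ and
$$
\phi_z(u)=T_{x,\rho}(z,\delta_\sigma u),\qquad\phi'_z(u)=T'_{f(x),\lambda\rho}(F(z),\delta_\sigma u).
$$
All the following estimates are uniform in $z$. We have $\E(y,10\sigma\rho)\leq C\sigma^{-\nu}\Lambda^{-4}$. Therefore $f_{y,\sigma\rho}\to\id$ on $\bar B_1$,
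\begin{equation}\label{eqn_weight}
\int_{B_1}(1+\Lambda|a_{y,\sigma\rho}|)\leq C
\end{equation}
for large $j$, and $e(y,\sigma\rho)\to0$. Let $P_z$ be a minimizer for $e(y,\sigma\rho)$.

By \eqref{eqn_transition} we have $F\circ\phi_z=\phi'_z\circ f_{y,\sigma\rho}$ and $a_{x,\rho}\circ\phi_z=a_{y,\sigma\rho}$. So on $B_1$ we may write $(v-v_\infty)\circ\phi_z=g_z+q_z$, where
\begin{align*}
g_z&=E^{-1}(\phi'_z\circ f_{y,\sigma\rho}-\phi'_z\circ P_z),\\
q_z&=E^{-1}(\phi'_z\circ P_z-P\circ\phi_z)-v_\infty\circ\phi_z.
\end{align*}
Since $\phi'_z$ is $C\sigma$-Lipschitz on bounded sets,
\begin{equation}\label{eqn_gz}
\int_{B_1}|g_z|\,(1+\Lambda|a_{y,\sigma\rho}|)\leq C\sigma E^{-1}e(y,\sigma\rho).
\end{equation}
The three compositions in $q_z$ are almost polynomial. So $q_z$ is within $o(1)$ of a polynomial of bounded degree. Choose finitely many functions $\chi_i\in C_c^\infty(B_1)$ which separate the polynomials of this degree. Then
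$$
\sup_{B_1}|q_z|\leq C\sum_i\Big|\int\chi_iq_z\Big|+o(1).
$$
Now $\int\chi_i\,(v-v_\infty)\circ\phi_z\to0$. Indeed, after a change of variables this integral pairs $v-v_\infty$ with a function uniformly close to $\sigma^{-\nu}\chi_i(\delta_\sigma^{-1}(z^{-1}\,\cdot\,))$, and as $z$ varies the latter functions form a precompact family supported in $B_{3/4}$. Together with \eqref{eqn_gz}, this gives
$$
\sup_{B_1}|q_z|\leq C\sigma E^{-1}e(y,\sigma\rho)+o(1).
$$
Using \eqref{eqn_weight} and \eqref{eqn_gz}, we conclude that
$$
\int_{B_1}\big(|v-v_\infty|(1+\Lambda|a|)\big)(\phi_z(u))\,du\leq C\sigma E^{-1}e(y,\sigma\rho)+o(1).
$$

Integrate this over $z\in B_{1/2}$. By \eqref{eqn_violation}, the right hand side contributes at most $C\sigma^{1/4}+o(1)$. For fixed $u\in B_1$, the map $z\mapsto\phi_z(u)$ converges smoothly to right translation by $\delta_\sigma u$. So for large $j$ its Jacobian is at most $2$, and the image of $B_{1/2}$ contains $B_{1/4}$. Fubini's theorem now gives \eqref{eqn_strong}.

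\medskip
\emph{Step 3: Conclusion.}

Let $Q$ be the Taylor polynomial of $v_\infty$ at $0$ of degree $m+s$. By Step 1 the coefficients of $v_\infty$ are at most $C\theta^{-m}$, so $|v_\infty-Q|\leq C\theta^{s+1}$ on $B_\theta$. We have $f_{x,\theta\rho}=\delta_\theta^{-1}\circ F\circ\delta_\theta\to\id$, so we may use $\delta_\theta^{-1}\circ(P+EQ)\circ\delta_\theta$ as a competitor for $E=e(x,\theta\rho)$. Dividing by $E$ and using \eqref{eqn_strong}, we obtain
$$
1\leq\theta^{-s-\nu}\int_{B_\theta}|v-Q|\,(1+\Lambda|a|)\leq C\theta+C\theta^{-s-\nu}\sigma^{1/4}+o(1).
$$
This is impossible if $\theta$, and then $\sigma$, were chosen small enough.
\end{proof}

From now on we take $\theta<\frac18$ and $\sigma=\theta^l$ for an integer $l\geq2$, and we write
$$
\rho_k=\theta^kR,\qquad e_k(x)=e(x,\rho_k).
$$

\subsection{Proof of Proposition~\ref{prop_smooth}}
Choose $m>\nu$ with $(m-1)/s-N>k_0$. Take $\theta,\sigma,\Lambda$ as in Lemma~\ref{lem_three_scales}, and let $\eps=\Lambda^{-4}$. Fix a large $j$ for which \eqref{eqn_all_scales} holds.

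For $x\in B(x_j,R)$ and $t>0$ put
$$
b(x)=R-d(x,x_j),\qquad w_k(x)=\Big(\frac{\rho_k}{b(x)}\Big)^{m-1}+t,\qquad\Gamma_t=\sup_{x,k}\frac{e_k(x)}{w_k(x)}.
$$
Then $\Gamma_t\leq1/t$. Suppose $\rho_k\leq b(x)/2$. We have $\theta^mw_k(x)\leq\theta w_{k+1}(x)$, and $w_{k+l}\leq w_{k+1}(x)$ on $B(x,\rho_k)$. So \eqref{eqn_three_scales} gives
$$
e_{k+1}(x)\leq\big((\theta+\sigma^{3/4})\Gamma_t+\theta^{1-m}\big)\,w_{k+1}(x).
$$
If instead $\rho_k>b(x)/2$, then $e_{k+1}(x)\leq1\leq(2/\theta)^{m-1}w_{k+1}(x)$. Finally $e_0\leq w_0$. Hence $\Gamma_t\leq\frac12\Gamma_t+(2/\theta)^{m-1}$. Letting $t\to0$ we obtain
$$
e_k(x)\leq C\rho_k^{m-1}\qquad\text{for }x\in B(x_j,R/2),
$$
where $C$ may now depend on $j$.

Fix smooth coordinates near $p$ and $p'$. Let $k$ be large, let $\rho=\rho_k$, and let $P$ be a minimizer for $e_k(x)$. On $\Psi_{x,\rho}(B_1)$, the mapping
$$
\Psi'_{f(x),1}\circ\delta_{\lambda\rho}\circ P\circ\delta_\rho^{-1}\circ\Psi_{x,1}^{-1}
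$$
is within $C\rho^{m-1}$ of $f$ in $L^1$. Replace the two outer maps by their Taylor polynomials of degree $m+s$. This changes the composition by $O(\rho^m)$, and makes it a polynomial of degree at most $(m+s)^3$. The set $\Psi_{x,\rho}(B_1)$ contains a coordinate ball of radius $c\rho^s$ about $x$. Thus on each coordinate ball of small radius $t$ centered in $B(x_j,R/2)$, the mean distance from $f$ to some polynomial of degree $\leq(m+s)^3$ is $O(t^{(m-1)/s-N})$. The exponent exceeds $k_0$, so $f$ is $C^{k_0}$ by Campanato's theorem \cite{Cam}.\qed

\section{Extremality and propagation of smallness}\label{sec_extremality}

This section is devoted to the proof of Proposition~\ref{prop_propagation}. The strategy is to select an essentially largest ball on which \eqref{eqn_all_scales} fails, to sum the excess over all scales above it, and then to contradict \eqref{eqn_extremal}.

Take $m=\nu+1$, and choose $\theta$, $\sigma=\theta^l$, $\Lambda$ as in Lemma~\ref{lem_three_scales}. We also require $C_1\theta\leq\frac14$ and $C_1\sigma^{1/2}\leq\frac14$, where $C_1$ is the constant in \eqref{eqn_recursion} below; it depends only on the Ahlfors regularity of $M$ near $p$.

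It suffices to treat small $\eps\in(0,\Lambda^{-4})$. Suppose \eqref{eqn_all_scales} fails for infinitely many $j$, and restrict attention to these. In what follows, constants $C$ may depend on $\theta,\sigma,\Lambda$, but not on $\eps$ or $j$. We write $O(\tau)$ for any quantity bounded in absolute value by
$$
C\eps^{1+\frac1{4\nu}}+o(1).
$$
We will show that $\eps=O(\tau)$, which is a contradiction if $\eps$ is small.

\medskip
\emph{Step 1: Choice of a ball.}

Call $(y,\rho)$ \emph{heavy} if $y\in B(x_j,4R)$, $0<\rho\leq10R$ and $\E(y,\rho)\geq\eps$. By (A3), heavy pairs satisfy $\rho\leq o(1)R$.

Let $h(y)$ be the distance from $y$ to $B(x_j,R)$. The supremum of $\rho-h(y)^2/R$ over all heavy pairs is positive, by assumption. Choose a heavy pair $(z,r)$ which attains at least half of it. Then the supremum is at most $2r$, and $h(z)^2\leq rR$. In particular $z\in B(x_j,2R)$. Since $h(y)^2\leq2h(z)^2+2d(y,z)^2$, we find that
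\begin{equation}\label{eqn_heavy}
\rho\leq4r+2d(y,z)^2/R\qquad\text{for every heavy pair }(y,\rho).
\end{equation}
Taking $y=z$ gives
\begin{equation}\label{eqn_above}
\E(z,t)<\eps\qquad\text{for }4r<t\leq10R.
\end{equation}

\medskip
\emph{Step 2: The balls on which Lemma~\ref{lem_three_scales} is unavailable.}

Let $Z_k$ be the set of $y\in B(z,R)$ with $\E(y,10\rho_k)>\Lambda^{-4}$, and put
$$
\beta_k=\sup_{r\leq t\leq R}\Big(\frac{\rho_k}t\Big)^{1/4}\fint_{B(z,t)}\mathbf 1_{Z_k}.
$$
We claim that
\begin{equation}\label{eqn_beta}
\sum_k\beta_k=O(\tau).
\end{equation}

Let $\kappa=C\eps^{1/\nu}$ with $C$ large; we may assume that $\kappa\leq\frac1{80}$. If $y\in Z_k$, then $(y,10\rho_k)$ is heavy, so $\rho_k\leq o(1)R$. By Ahlfors regularity and the choice of $\kappa$, the pair $(y,\rho_k/\kappa)$ is heavy as well.

First consider the $k$ with $\rho_k>8\kappa r$. By \eqref{eqn_heavy}, every $y\in Z_k$ satisfies $d(y,z)^2\geq R\rho_k/(4\kappa)\geq R\rho_k$. So only $t\geq(R\rho_k)^{1/2}$ matters in the definition of $\beta_k$, and $\beta_k\leq(\rho_k/R)^{1/8}$. Since $\beta_k=0$ unless $\rho_k\leq o(1)R$, these terms add up to $o(1)$.

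Now suppose $\rho_k\leq8\kappa r$, so that $10\rho_k\leq r$. For $r\leq t\leq R$, Fubini's theorem and \eqref{eqn_above} give
$$
\fint_{B(z,t)}\mathbf 1_{Z_k}\leq\Lambda^4\fint_{B(z,t)}\E(\cdot,10\rho_k)\leq C\,\E(z,5t)\leq C\eps.
$$
Hence $\beta_k\leq C\eps(\rho_k/r)^{1/4}$. These terms add up to at most $C\eps\kappa^{1/4}$, and \eqref{eqn_beta} follows.

\medskip
\emph{Step 3: The excess is summable.}

Put
$$
S_k=\sup\Big\{\Big(\frac{\rho_k}t\Big)^{1/4}\fint_{B(z,t)}e_k\ :\ \max(\rho_k,r)\leq t\leq R\Big\}.
$$
Since $S_k\leq(\rho_k/r)^{1/4}$, the sum of the $S_k$ is finite. Also put
$$
\gamma_k=(2\theta^{k-1})^{1/4}\sup_{B(z,R)}e_k.
$$
For fixed $k$ we have $\gamma_k\to0$, by (A3) and Lemma~\ref{lem_close}. So $S_0=o(1)$, and $\sum_k\gamma_k=o(1)$ by dominated convergence. We claim that
\begin{equation}\label{eqn_recursion}
S_{k+1}\leq C_1\theta S_k+C_1\sigma^{1/2}S_{k+l}+\rho_k^m+\beta_k+\gamma_{k+1}.
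\end{equation}

Let $t$ be as in the definition of $S_{k+1}$, and let $t'=\max(t,\rho_k)\leq t/\theta$. If $2t'>R$, then $t\geq\theta R/2$, and the corresponding term is at most $\gamma_{k+1}$. So suppose $2t'\leq R$. Since $e\leq1$, Lemma~\ref{lem_three_scales} shows that every $y\in B(z,R)$ satisfies
\begin{equation}\label{eqn_pointwise}
e_{k+1}(y)\leq\theta^me_k(y)+\sigma^{3/4}\fint_{B(y,\rho_k)}e_{k+l}+\rho_k^m+\mathbf 1_{Z_k}(y).
\end{equation}
Average this over $B(z,t)$. Up to constants depending only on Ahlfors regularity, the first two terms are bounded by
\begin{align*}
\theta^{m-\nu}\fint_{B(z,t')}e_k&\leq\theta\Big(\frac{t'}{\rho_k}\Big)^{1/4}S_k,\\
\sigma^{3/4}\fint_{B(z,2t')}e_{k+l}&\leq\sigma^{1/2}\Big(\frac{2t'}{\rho_k}\Big)^{1/4}S_{k+l}.
\end{align*}
Multiplying by $(\rho_{k+1}/t)^{1/4}\leq(\rho_k/t')^{1/4}$ gives \eqref{eqn_recursion}.

Now sum \eqref{eqn_recursion} over $k$ and absorb the first two terms on the right. By \eqref{eqn_beta} we get $\sum_kS_k=O(\tau)$.

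Let $k_*$ be the largest $k$ with $\rho_k\geq10r$. For $k\leq k_*$ we have $z\notin Z_k$ by \eqref{eqn_above}, so \eqref{eqn_pointwise} gives $e_{k+1}(z)\leq\frac12e_k(z)+S_{k+l}+\rho_k^m$. Therefore
\begin{equation}\label{eqn_sum}
\sum_{k\leq k_*}e_k(z)=O(\tau).
\end{equation}

\medskip
\emph{Step 4: The approximating polynomial is almost a translation.}

By \eqref{eqn_sum} we may assume that $e_k(z)<1$ for $k\leq k_*$. Let $P_k$ be the corresponding minimizers. Since $f_{z,\rho_{k+1}}=\delta_\theta^{-1}\circ f_{z,\rho_k}\circ\delta_\theta$, the coefficients of $P_{k+1}-\delta_\theta^{-1}\circ P_k\circ\delta_\theta$ are at most $C(e_k(z)+e_{k+1}(z))$.

For a polynomial mapping $P$, let $\langle P\rangle$ be the sum of the absolute values of the nonconstant coefficients of $P^i(u)-u^i$, over $i\leq n$. In these components, conjugation by $\delta_\theta$ multiplies a monomial of weighted degree $d\geq1$ by $\theta^{d-1}\leq1$. Thus
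$$
\langle P_{k+1}\rangle\leq\langle P_k\rangle+C\big(e_k(z)+e_{k+1}(z)\big).
$$
Since $P_0\to\id$, we get $\langle P_{k_*}\rangle=O(\tau)$ from \eqref{eqn_sum}.

From now on we work in the rescaled charts at $(z,\rho_{k_*})$, with $F=f_{z,\rho_{k_*}}$ and $P=P_{k_*}$. We have
\begin{equation}\label{eqn_F_P}
\int_{B_1}|F-P|\,(1+|a|)=O(\tau).
\end{equation}
By \eqref{eqn_linearized} and integration by parts, $\int\chi\Delta=O(\tau)$ for each fixed $\chi\in C^\infty_c(B_1)$. Since $\Delta$ is almost polynomial, it follows that $\Delta=O(\tau)$ uniformly on $B_1$. The rescaled frames converge to $\{\hat X_i\}$, so
$$
\hat\omega^\alpha(P)\hat X_iP=I_{\alpha i}+O(\tau)
$$
for $i\leq n<\alpha$. The bound on $\langle P\rangle$ gives the same estimate for $\alpha\leq n$. Hence
\begin{equation}\label{eqn_related}
\hat X_iP=\hat X_i(P)+O(\tau)
\end{equation}
for $i\leq n$. The error here is a polynomial of bounded degree, so its derivatives are also $O(\tau)$. We may therefore take brackets, and \eqref{eqn_related} follows for all $i\leq N$. Since the frame $\{\hat X_i\}$ has determinant $1$,
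\begin{equation}\label{eqn_det}
\det DP=1+O(\tau)\quad\text{on }B_1.
\end{equation}

\medskip
\emph{Step 5: Use of extremality.}

Fix $\psi\in C_c^\infty(B_{1/2})$ with $\psi\geq0$ and $\psi=1$ on $B_{1/4}$. By \eqref{eqn_above}, Lemma~\ref{lem_close} and \eqref{eqn_F_P}, both $F$ and $P$ are as close to the identity on $\bar B_1$ as we wish, once $\eps$ is small and $j$ is large. So $\psi(F)$ and $\psi(P)$ have compact support in $B_1$, both mappings have degree one over $B_{1/2}$, and $\psi(F)=1$ on $B_{1/5}$.

Let $\mu$ be the volume form dual to the rescaled frame in the source. Its density tends smoothly to $1$, as does that of its counterpart in the target. The degree formula \eqref{eqn_degree} gives
$$
\int_{B_1}\psi(F)\,J\,d\mu=\int\psi+o(1).
$$
On the other hand, by \eqref{eqn_F_P} and \eqref{eqn_det},
$$
\int_{B_1}\psi(F)\,d\mu=\int_{B_1}\psi(P)\det DP+O(\tau)=\int\psi+O(\tau).
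$$
Subtracting, we obtain
\begin{equation}\label{eqn_J_term}
\int_{B_1}\psi(F)\,(J-1)\,d\mu=O(\tau).
\end{equation}

For $i,k\leq n$, the $k$-th component of $Y_i$ is $I_{ki}+o(1)$. So \eqref{eqn_contact} and \eqref{eqn_related} give
$$
a_{ki}=X_i(F^k-P^k)+O(\tau)+o(1)\,|a|.
$$
Multiply by $\psi(P)$ and integrate by parts. Using \eqref{eqn_F_P} twice, we find that
\begin{equation}\label{eqn_a_term}
\int_{B_1}\psi(F)\,a\,d\mu=\int_{B_1}\psi(P)\,a\,d\mu+O(\tau)=O(\tau).
\end{equation}

Finally, $10r\leq\rho_{k_*}<10r/\theta$. So in our chart the heavy ball $B(z,r)$ lies in $B_{1/5}$ and has measure at least $1/C$. Integrating \eqref{eqn_extremal} against $\psi(F)\,d\mu$ and using \eqref{eqn_J_term} and \eqref{eqn_a_term}, we conclude that
$$
\eps\leq\E(z,r)\leq C\int_{B_1}\psi(F)\,|a|^2\,d\mu=O(\tau).
$$
This is the desired contradiction. Proposition~\ref{prop_propagation}, and with it Theorem~\ref{thm_regularity}, is proved.\qed

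\section{Mappings between manifolds of finite type}\label{sec_manifolds}

\subsection{Proof of Theorem~\ref{thm_main}}\label{subsec_main}
We must show that $f$ is a smooth contact local diffeomorphism on some open part of any nonempty open set $U\subset M$. We may shrink $U$ so that it has compact closure, there are adapted frames near $\bar U$ and $f(\bar U)$, and Lemma~\ref{lem_oscillation} applies near $\bar U$. The frames have the same degrees, since $D_Pf$ is an isomorphism almost everywhere. After changing the sign of $Y_1$ if necessary, we may also assume that $J_f>0$ almost everywhere.

Put $\lambda(x)=J_f(x)^{1/\nu}$ and $\Phi(x)=\delta_{\lambda(x)}^{-1}\circ D_Pf(x)$. These matrices have determinant $1$, and they are bounded because $D_Pf$ has bounded distortion. Let $K$ be the essential supremum of $|A|/\lambda$ on $U$. Choose points of differentiability $x_j\in U$ which are $L^2$-Lebesgue points of $A$, such that
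$$
|A(x_j)|/\lambda(x_j)\to K.
$$
We may assume that $x_j\to p$ and $\Phi(x_j)\to\Phi$. Then $\Phi$ is a graded isomorphism $\fg_p\to\fg'_{f(p)}$ of determinant $1$, and its first block $\Phi_1$ has norm $K$.

Replace $Y_i$ by $\sum_k\Phi_{ki}Y_k$. We are then in the setting of Section~\ref{sec_regularity}, with $p'=f(p)$. The Jacobian is unchanged, and $A$ is replaced by $\Phi_1^{-1}A$. In terms of the Euclidean norm $|B|_*=|\Phi_1B|/K$ on matrices, we now have
$$
|I|_*=1,\qquad|A|_*^\nu\leq J_f\quad\text{a.e. in }U,\qquad\lambda(x_j)^{-1}A(x_j)\to I.
$$

Take $\lambda_j=\lambda(x_j)$. If $R_j\to0$ fast enough, then $B(x_j,100R_j)\subset U$, and (A1) and (A3) hold. Lemma~\ref{lem_oscillation} gives (A2). Since $t\mapsto t^{\nu/2}$ is convex,
\begin{equation}\label{eqn_convex}
J\geq|I+a|_*^\nu\geq1+\nu\langle I,a\rangle_*+\frac\nu2|a|_*^2.
\end{equation}
This implies \eqref{eqn_extremal}, so Theorem~\ref{thm_regularity} applies.

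In a rigid Carnot group, a smooth contact diffeomorphism maps the right invariant vector fields to elements of $\fc$, and so intertwines real analytic flows. Hence it is real analytic.\qed

\subsection{Proof of Theorem~\ref{thm_lipschitz}}
If $D_Pf(x)$ exists and is not surjective, then $f(B(x,\rho))$ has measure $o(\rho^\nu)$. By the Vitali covering theorem, the image of the set of such points is null. Since $f$ also preserves null sets, $D_Pf$ is surjective on a set of positive measure. A surjective graded homomorphism between Carnot groups of equal homogeneous dimension is an isomorphism.

We can therefore find a small relatively compact open set $U$, and adapted frames with the same degrees near $\bar U$ and $f(\bar U)$, such that the essential supremum of $J_f$ on $U$ is a positive number $2b$. Choose $t>0$ with $t|A|^2\leq b$ almost everywhere in $U$.

Let $x_j\in U$ be points of differentiability and $L^2$-Lebesgue points of $A$, along which $J_f+t|A|^2$ tends to its essential supremum on $U$. We may assume that $x_j\to p$ and $D_Pf(x_j)\to\Phi$. Then $\det\Phi\geq b$, so $\Phi$ is an isomorphism. Change the frame $\{Y_i\}$ as in Subsection~\ref{subsec_main}, and take $\lambda_j=1$. If $R_j\to0$ fast enough we obtain an admissible sequence, where (A2) now follows from the Lipschitz bound. Almost everywhere in $U$,
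$$
(\det\Phi)\,J+t|\Phi_1(I+a)|^2\leq\det\Phi+t|\Phi_1|^2.
$$
Expanding the square gives \eqref{eqn_extremal}, so Theorem~\ref{thm_regularity} applies.\qed

\subsection{Proof of Corollary~\ref{cor_equivalence}}
In (1), the identity holds on a dense set by Theorem~\ref{thm_main}, and hence everywhere. Contact diffeomorphisms are locally bilipschitz, so only one implication in each of (2) and (3) needs proof. In (2), Theorem~\ref{thm_main} gives a contact diffeomorphism between some pair of open sets, and homogeneity does the rest.

For (3), let $f:G\supset U\to U'\subset M'$ be quasiconformal. Taking limits of the matrices $\Phi(x)$ from Subsection~\ref{subsec_main}, we see that every tangent cone of $U'$ is isomorphic to $G$. To any manifold with this property, Tanaka \cite{Tan,Zel} attaches a fiber bundle with a smooth frame on its total space. The construction is natural under restriction and under contact diffeomorphisms, and local equivalences of frames descend to local contact diffeomorphisms. For $G$ itself, the structure functions of the frame are the structure constants of $\fc$.

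By Theorem~\ref{thm_main}, the structure functions for $U'$ take these same constant values over a dense open set, and so everywhere. Frames with the same constant structure functions are locally equivalent, and (3) follows.\qed

\section{Rigid Carnot groups}\label{sec_groups}

Let $G$ be rigid, and let $f:G\supset U\to U'\subset G$ be quasiconformal, with $U$ connected. Call a point \emph{regular} if $f$ is a smooth diffeomorphism near it. The regular set is open, and it is dense by Theorem~\ref{thm_main}. If it is not all of $U$, then each of its components has a boundary point in $U$, and such a point is not regular.

\subsection{Unique continuation}

\begin{lemma}\label{lem_extension}
Let $\Omega$ be a component of the regular set, and let $p\in U\cap\partial\Omega$. Then on some ball $B$ about $p$ there is a real analytic contact embedding $\phi$ which agrees with $f$ on $B\cap\bar\Omega$.
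\end{lemma}

\begin{proof}
Let $\fc_x\subset\fc$ be the subalgebra of fields vanishing at $x$. Since $\fc$ contains the right invariant fields, $\fc_x$ has codimension $N$ and depends continuously on $x$. It also determines $x$, because it contains the generator of the dilations centered at $x$.

Pushforward by $f|_\Omega$ defines an automorphism $\alpha$ of $\fc$. We have $\alpha(\fc_x)=\fc_{f(x)}$ for $x\in\Omega$, and by continuity for $x\in U\cap\bar\Omega$. By Lie's theorem, an isomorphism of finite dimensional transitive Lie algebras of analytic vector fields which matches isotropy subalgebras is induced by a local analytic diffeomorphism. So there is such a diffeomorphism $\phi$ on a ball $B$ about $p$, with $\phi(p)=f(p)$ and $\phi_*=\alpha$. Then $\fc_{\phi(x)}=\alpha(\fc_x)$, so $\phi=f$ on $B\cap\bar\Omega$. Being analytic and contact on an open subset, $\phi$ is contact on $B$.
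\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_ucp}]
If the conjecture holds for $G$, then quasiconformal embeddings are real analytic, and unique continuation follows. Conversely, suppose some $f$ has a nonregular point, and take $\Omega$, $p$, $\phi$ as in Lemma~\ref{lem_extension}. On a small ball about $p$, the quasiconformal embedding $\phi^{-1}\circ f$ fixes a nonempty open set pointwise. It is not the identity, because $p$ is not regular.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_everywhere}}
(1). Suppose there is a nonregular point, and take $\Omega$, $p$, $\phi$ as in Lemma~\ref{lem_extension}. By continuity, $A(p)$ is the horizontal derivative of $\phi$ at $p$, so it is invertible. By the claim in the proof of Theorem~\ref{thm_regularity}, the point $p$ is regular. This is a contradiction.

\medskip
(2). If no such $K_0$ exists, there are quasiconformal homeomorphisms $f_j$ with $K_j:=H_{f_j}\to1$ and $f_j(0)=0$, for which $0$ is not regular. After composing with dilations on both sides, we may assume that $f_j$ is $\eta$-quasisymmetric on $B_j$, with $\eta$ independent of $j$, and that $\diam f_j(B_1)=1$. A subsequence converges locally uniformly to a quasisymmetric embedding $g$.

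Let $\|\cdot\|$ denote the operator norm. The image of $B_1$ under $D_Pf_j$ contains the ball of radius $\|A_j\|/K_j$, so
\begin{equation}\label{eqn_small_distortion}
(|A_j|^2/n)^{\nu/2}\leq\|A_j\|^\nu\leq K_j^\nu\,|J_{f_j}|.
\end{equation}
By \eqref{eqn_degree}, every ball $B$ therefore satisfies
\begin{equation}\label{eqn_lsc}
\limsup_j\int_B\|A_j\|^\nu\leq\vol g(\bar B)=\int_B|J_g|.
\end{equation}
The entries of $A_j$ are the horizontal derivatives of the first $n$ components of $f_j$, so $A_j\rightharpoonup A_g$ weakly in $L^\nu_{\loc}$. By lower semicontinuity, $\|A_g\|^\nu\leq|J_g|$ almost everywhere. Thus $D_Pg$ maps $B_1$ onto the ball of radius $\|A_g\|$, and so it is a similarity. This means that $g$ and $g^{-1}$ are $1$-quasiconformal (see \cite{CCLO}), and hence smooth \cite{CC}.

In particular $D_Pg(0)$ is a similarity. Rescale the $f_j$ again, along a diagonal sequence, and compose with the inverse of this similarity. We may then assume that $g=\id$, and so $J_{f_j}>0$ for large $j$. By \eqref{eqn_small_distortion} and \eqref{eqn_lsc} we have $\limsup\fint_{B_1}|A_j|^2\leq n=|I|^2$. Hence $A_j\to I$ strongly in $L^2(B_1)$.

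Take $x_j=0$, $\lambda_j=1$, and let $R_j\to0$ slowly. In view of Lemma~\ref{lem_oscillation}, this gives an admissible sequence. As in \eqref{eqn_convex}, inequality \eqref{eqn_small_distortion} implies \eqref{eqn_extremal}. By Theorem~\ref{thm_regularity}, the point $0$ is regular for $f_j$ when $j$ is large, which is a contradiction.

\medskip
(3). We verify the condition in Corollary~\ref{cor_ucp}. Suppose that the interior $\Omega$ of the fixed point set of $f$ is nonempty. Let $W$ be one of the given subspaces, and let $G_W$ be the closed subgroup it generates. Since $D_Pf$ preserves $W$, equation \eqref{eqn_chain} shows that the map $y\mapsto f(y)G_W\in G/G_W$ is constant along the integral curves in $U$ of any $X\in W$.

Let $x\exp([0,T]X)\subset U$ be such a curve, with $x\in\Omega$. Let $O=B\exp([0,T]X)\subset U$, where $B\subset\Omega$ is a small ball about $x$. For $y\in O$ we have $f(y)=y\,k(y)$ with $k(y)\in G_W$. Let $k_1(y)\in W$ be the first layer component of $\log k(y)$. At a regular point $y\in O$, the contact condition says that
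$$
\operatorname{Ad}_{k^{-1}}Y+k^{-1}dk(Y)\in V_1\qquad\text{for all }Y\in V_1.
$$
The second summand lies in the Lie algebra of $G_W$. Taking components in $V_2$, we get $[k_1(y),V_1]\subset[W,W]$, and so $k_1(y)=0$.

Regular points are dense, so $k_1$ vanishes on $O$. Hence $A=I$ almost everywhere in $O$. As in the proof of Lemma~\ref{lem_close}, $f$ is a left translation on the connected set $O$, and so it is the identity there.

Thus $\Omega$ is invariant under the local flows of a family of vector fields which spans $V_1$. By Chow's theorem, $\Omega=U$.\qed

\end{document}
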